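\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\les}{\lesssim}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\bV}{\bar V}
\newcommand{\bD}{\bar D}
\newcommand{\jap}{\langle\nabla\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[The inviscid limit below the Lipschitz threshold]
{The inviscid limit of the compressible Navier--Stokes--Fourier system below the Lipschitz threshold}
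\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The compressible Euler equations in $\R^{1+3}$ are locally well-posed for data in $H^s$, $s>2$, with smoother vorticity and entropy, and they are ill-posed for $s=2$. For viscous flows, the available bounds that are uniform in the viscosity require $s>\frac52$. We close this gap of half a derivative for the full Navier--Stokes--Fourier system of a polytropic gas. For the rough data of the Euler theory, the viscous solutions have a lifespan and an $H^s$ bound independent of the viscosity. As the viscosity tends to zero they converge in $H^s$ to the Euler solution, on every compact part of its lifespan. The proof combines a regularity criterion of Serrin type for the distance between the two flows with Strichartz estimates on the inviscid background.
\end{abstract}
\maketitle

\section{\bf Introduction}

A viscous, heat conducting gas in $\R^3$ with density $\rho$, velocity $v$ and temperature $\theta$ obeys the Navier--Stokes--Fourier system\footnote{Repeated indices are summed from $1$ to $3$. We write $\|\cdot\|$ for the norm of $L^2(\R^3)$, and $L^aX$ for $L^a$ in time with values in $X$.}
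\begin{equation}\label{NSF}
\left\{\begin{aligned}
&\p_t\rho+\dv(\rho v)=0,\\
&\p_t(\rho v)+\dv(\rho v\otimes v)+\nabla p=\nu\dv\tau,\\
&\p_t(\rho E)+\dv\big((\rho E+p)v\big)=\nu\dv(\tau v+\kappa\nabla\theta),
\end{aligned}\right.
\end{equation}
where $E=e+\frac12|v|^2$ and $\tau=\mu(\nabla v+\nabla v^T)+\mu'(\dv v)I$. The parameter $\nu\in(0,1]$ measures the dissipation, and $\nu=0$ gives the Euler equations. The pressure $p$, the internal energy $e$, the entropy $S$ and the coefficients $\mu,\mu',\kappa$ are smooth functions of $(\rho,\theta)\in(0,\infty)^2$, subject to
\begin{equation}\label{thermo}
\theta\,dS=de-p\rho^{-2}d\rho,\qquad p_\rho,\ e_\theta,\ \mu,\ 2\mu+\mu',\ \kappa>0 .
\end{equation}
The gas is \emph{polytropic} if $p=\rho\theta$ and $e=\theta/(\gamma-1)$ with $\gamma>1$. In that case $p=\rho^\gamma \exp h$, where $h=\log(\theta\rho^{1-\gamma})$ is the normalized entropy.

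We put $V=(\rho,v,\theta)$, $U=(v,\theta)$ and $V_\infty=(1,0,1)$. Let $\mathcal X^s_T$ be the class of $V$ such that $V-V_\infty\in C([0,T];H^s)$, $\nabla U\in L^2([0,T];H^s)$, and $\rho,\theta$ have positive lower bounds. Our main result solves \eqref{NSF} uniformly in $\nu$ for data whose gradient need not be bounded.

\begin{theorem}[Main Theorem]\label{main}
Let the gas be polytropic, let $2<s_0<s\le\frac52$, and let the data $V_0$ satisfy
\begin{equation}\label{data}
\|V_0-V_\infty\|_{H^s}+\|\rho_0^{-1}\curl v_0\|_{H^{s_0}}+\|h_0\|_{H^{s_0+1}}\le M_0,
\qquad \rho_0,\theta_0\ge M_0^{-1}.
\end{equation}
\begin{enumerate}
\item[(i)] There are $T_*,C>0$, depending only on $M_0,s,s_0$ and the constitutive functions, such that for every $0<\nu\le1$ the system \eqref{NSF} has a unique solution $V^\nu\in\mathcal X^s_{T_*}$ with data $V_0$, and
\begin{equation}\label{unif}
\|V^\nu-V_\infty\|_{L^\infty H^s}+\nu^{\frac12}\|\nabla U^\nu\|_{L^2H^s}\le C .
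\end{equation}
\item[(ii)] Let $\bV$ be the Euler solution with data $V_0$, and let $T_E$ be its maximal time of existence in the class of Theorem \ref{AZ} below. For each $T<T_E$ there are $\nu_0,\delta,C>0$ such that, for $0<\nu\le\nu_0$, the solution $V^\nu$ belongs to $\mathcal X^s_T$ and satisfies on $[0,T]$ both \eqref{unif} and
\begin{equation}\label{rate}
\nu^{-1}\|V^\nu-\bV\|_{L^\infty L^2}+\nu^{-\frac12}\|V^\nu-\bV\|_{L^\infty H^{s-1}}
+\nu^{-\frac12-\delta}\|V^\nu-\bV\|_{L^2L^\infty}\le C .
\end{equation}
Moreover $V^\nu-\bV\to0$ in $C([0,T];H^s)$ as $\nu\to0$.
\end{enumerate}
\end{theorem}

\subsection{Earlier work}
For fixed $\nu>0$ the local theory of \eqref{NSF} is classical \cite{MN,Ka,Se}, and Danchin \cite{D2} brought it down to critical Besov spaces. That theory lives on parabolic smoothing, and the lifespan it provides shrinks to zero with $\nu$.

Bounds independent of $\nu$ come from the hyperbolic energy method. It controls the $H^s$ norm by $\exp(C\int\|\nabla V\|_{L^\infty}dt)$ and closes by Sobolev embedding when $s>\frac52$. Uniform estimates in this range are contained in the work of Klainerman and Majda \cite{KM} for barotropic fluids and of Alazard \cite{Al} for the full system; see \cite{GLZ} for flows with vacuum. In the incompressible case, convergence in the topology of the data was proved in \cite{Ma,GLY}, again for Lipschitz data. The relative energy method \cite{Su,Fe} shows that suitable weak solutions converge in the energy norm to a regular Euler solution. It gives no information on their regularity or uniqueness.

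The inviscid theory has meanwhile passed below $\frac52$. Smith and Tataru \cite{ST} solved quasilinear wave equations in $\R^{1+3}$ for $s>2$, which covers irrotational isentropic flows. Vorticity and entropy were added by Disconzi, Luo, Mazzone and Speck \cite{DLMS}, by Wang \cite{W}, and by Andersson and Zhang \cite{AZ}. At $s=2$ shocks can form instantaneously \cite{Li,ACY}. Thus Theorem \ref{main} reaches the threshold of the limit problem for the acoustic part of the data. To our knowledge it is the first result on uniform $H^s$ bounds for \eqref{NSF} with $s\le\frac52$. We do not claim that the conditions on vorticity and entropy in \eqref{data} are optimal.

\subsection{Admissible Euler flows and the bootstrap assumption}
Given an Euler solution $\bV$, a bar denotes evaluation at $\bV$. We set $\bD=\p_t+\bar v\cdot\nabla$, and $c^2=p_\rho+\theta p_\theta^2/(\rho^2e_\theta)$ is the square of the sound speed.

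\begin{definition}\label{adm}
Let $2<s\le\frac52$. An Euler solution with $\bV-V_\infty\in C([0,T];H^s)$ and $\inf\bar\rho,\inf\bar\theta>0$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item[(A1)] $\nabla\bV\in L^2([0,T];C^\alpha)$ for some $\alpha\in(0,1)$.
\item[(A2)] For each $\epsilon>0$ there is $C_\epsilon$ such that, for all $t_0\in[0,T)$, the solutions of $\bD^2f=\bar c^2\Delta f$ satisfy
$$\|\jap^{-\epsilon}f\|_{L^2([t_0,T];L^\infty)}\le C_\epsilon\|(f,\bD f)(t_0)\|_{H^1\times L^2}.$$
\end{enumerate}
\end{definition}

Under (A1) this wave equation is well-posed in $H^1\times L^2$. By the energy inequality and Duhamel's formula, (A2) is unaffected by first order terms with coefficients in $L^1L^\infty$, and it passes to finite unions of adjacent time intervals. The only fact we take from the rough Euler theory is the following part of \cite[Theorem 1.1]{AZ}; its last assertion is item (3) there, with $r=1$.

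\begin{theorem}[Andersson--Zhang]\label{AZ}
For a polytropic gas and data satisfying \eqref{data}, the Euler equations have a unique solution on an interval $[0,T_0]$ with
$$(\log\bar\rho,\bar v)\in C_tH^s,\qquad \bar\rho^{-1}\curl\bar v\in C_tH^{s_0},\qquad \bar h\in C_tH^{s_0+1}.$$
The gradient of $(\log\bar\rho,\bar v,\bar h)$ lies in $L^2(L^\infty\cap\dot B^{s_0-2}_{\infty,2})$, and \emph{(A2)} holds. The time $T_0$ and all the bounds depend only on $M_0,s,s_0,\gamma$, and on $\epsilon$ in \emph{(A2)}.
\end{theorem}

These solutions are therefore admissible, with $\alpha=s_0-2$. We deduce Theorem \ref{main} from a statement valid for every equation of state.

\begin{theorem}\label{transfer}
Assume \eqref{thermo}, and let $\bV$ be admissible on $[0,T]$. Put
$$\beta=\frac{s-2}{2(s-1)},\qquad \delta=\tfrac14\min(\alpha,\beta).$$
There are $\nu_0,C>0$ such that for $0<\nu\le\nu_0$ the system \eqref{NSF} with data $\bV(0)$ has a unique solution $V^\nu\in\mathcal X_T^s$. It satisfies \eqref{unif} and \eqref{rate}, and $V^\nu-\bV\to0$ in $C([0,T];H^s)$. The constants depend on $\bV$ only through the norms, lower bounds and constants in Definition \ref{adm}.
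\end{theorem}

The proof is a continuity argument. For a solution $V$ of \eqref{NSF} on $[0,T_1]$, $T_1\le T$, we write
\begin{equation}\label{wb}
W=V-\bV,\qquad w(t)=\|W(t)\|_{L^\infty},\qquad b(t)=\nu^{-\frac12}w(t)+\nu^{\frac12}\|\nabla U(t)\|_{L^\infty}.
\end{equation}
With a small $\eta$ and a large $M$ to be fixed later, we assume on $[0,T_1]$ that
\begin{equation}\label{BA}
w\le\eta,\qquad \|V-V_\infty\|_{L^\infty H^s}+\nu^{\frac12}\|\nabla U\|_{L^2H^s}\le M,\qquad \|w\|_{L^2}\le\nu^{\frac12+\frac\delta2},\tag{\bf BA}
\end{equation}
and we improve all three bounds.

\subsection{Outline of the reduction}
The proofs for the Euler equations rely on the wave equations satisfied by the acoustic metric and on the extra regularity of vorticity and entropy. Dissipation spoils both. It adds third order terms to the wave equations, and heat conduction feeds rough sound waves into the entropy. Nor does it smooth the density. For these reasons we use only the acoustic geometry of the inviscid flow.

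\subsubsection*{$\bullet$ Reduction to a distance estimate}
At frequency $\la$, replacing the coefficients of the viscous flow by those of $\bV$ adds $\la w$ to the growth rate of the energy. The damping rate $\nu\la^2$ absorbs this at the price of $\nu^{-1}w^2$. Hence the $H^s$ norm stays bounded as long as $\|w\|_{L^2}\les\nu^{1/2}$. This is Serrin's $L^2L^\infty$ condition, imposed on the difference of the two flows.

\subsubsection*{$\bullet$ The acoustic part}
Energy estimates give $\|W\|_{H^1}\les\nu^{1/2+\beta}$, with $\beta>0$ precisely because $s>2$. This falls half a derivative short of $L^\infty$. For the pressure and the potential part of the velocity, (A2) supplies the missing half derivative. The same mechanism underlies the stability estimate in \cite{ST}.

\subsubsection*{$\bullet$ Normalization of the convected part}
The entropy and the solenoidal velocity do not disperse. We estimate them in $L^q$, for large $q$, from transport-diffusion equations. Diffusion can absorb the terms $W\p W$ only if they are in divergence form. A quadratic correction of $W$, dictated by the conservation laws, puts them in that form.

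\medskip
Section \ref{sec2} contains the energy estimate. In Section \ref{sec3} we reduce Theorems \ref{main} and \ref{transfer} to the distance estimate, Theorem \ref{dist}, which is proved in Sections \ref{sec4} and \ref{sec5}. Two auxiliary lemmas are proved in the appendices.

\section{\bf Energy estimates uniform in the viscosity}\label{sec2}

With $D=\p_t+v\cdot\nabla$, the system \eqref{NSF} reads
\begin{equation}\label{prim}
\begin{gathered}
D\rho+\rho\dv v=0,\qquad Dv+\rho^{-1}(p_\rho\nabla\rho+p_\theta\nabla\theta)=\nu\rho^{-1}\dv\tau,\\
D\theta+\frac{\theta p_\theta}{\rho e_\theta}\dv v=\frac{\nu}{\rho e_\theta}\big(\dv(\kappa\nabla\theta)+\tau:\nabla v\big).
\end{gathered}
\end{equation}
We abbreviate it as
\begin{equation}\label{sys}
\p_tV+A^j(V)\p_jV=\nu(0,\N),\qquad \N=B^{ij}(V)\p_i\p_jU+G^j\p_jV .
\end{equation}
Here $G^j$ is linear in $\nabla U$ with coefficients smooth in $V$, and
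\begin{equation}\label{B}
B^{ij}\p_i\p_jU=\Big(\frac{2\mu+\mu'}{\rho}\nabla\dv v-\frac\mu\rho\curl\curl v,\ \frac{\kappa}{\rho e_\theta}\Delta\theta\Big).
\end{equation}
The positive matrix $A^0=\operatorname{diag}(p_\rho/\rho,\ \rho I,\ \rho e_\theta/\theta)$ makes each $A^0A^j$ symmetric.

By an \emph{$H^4$ solution} we mean a solution in $\mathcal X^4_{T_1}$. For fixed $\nu>0$ and $H^4$ data such a solution exists for a short time, and it continues as long as its $H^4$ norm stays bounded and its values stay in a compact subset of $\{\rho,\theta>0\}$; see \cite{Ka,Se}.

Let $\la$ range over $1,2,4,\dots$. Let $P_{\le\la}$ have symbol $\chi(\xi/\la)$, where $\chi$ is smooth and radial, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. We set $P_1=P_{\le1}$, $P_\la=P_{\le\la}-P_{\le\la/2}$ for $\la\ge2$, and $f_\la=P_\la f$. Before $P_\la$ or a Sobolev norm is applied to a function $\Phi(V)$, the constant $\Phi(V_\infty)$ is always subtracted. A \emph{weight} is a sequence with $m_1=1$ and $2^{s-1}\le m_{2\la}/m_\la\le2^4$. Define
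$$\|f\|_{(m)}^2=\sum_\la m_\la^2\|f_\la\|^2,\qquad [f]_\la=\sum_{\la'\ge\la/4}\frac{\la'}{\la}\|f_{\la'}\|.$$
For $V$ with values in a fixed compact set we have, uniformly in the weight,
\begin{equation}\label{tame}
\begin{gathered}
\sum_\la m_\la^2[f]_\la^2\les\|f\|_{(m)}^2,\qquad \|\Phi(V)\|_{(m)}\les\|V\|_{(m)},\\
\|fg\|_{(m)}\les\|f\|_{L^\infty}\|g\|_{(m)}+\|g\|_{L^\infty}\|f\|_{(m)} .
\end{gathered}
\end{equation}
The first bound is Young's inequality. It uses only $m_{2\la}/m_\la\ge2^{s-1}>2$, so it also holds for $\la m_\la$. The other two are the composition and product estimates of \cite[Chapter 2]{BCD}, whose proofs use only the two-sided bound on $m_{2\la}/m_\la$. We also need the paraproduct estimates
\begin{equation}\label{prod}
\begin{gathered}
\|fg\|_{H^r}\les\|f\|_{H^s}\|g\|_{H^r}\quad(0\le r\le s),\\
\|f\p g\|_{H^{s-1}}\les\|f\|_{L^\infty}\|g\|_{H^s}+\|g\|_{L^\infty}\|f\|_{H^s}.
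\end{gathered}
\end{equation}
Finally, let $L_0,L_1$ be Fourier multipliers with symbols in $S^0_{1,0}$, $S^1_{1,0}$ respectively, and let $1<q<\infty$. The Calder\'on--Coifman--Meyer commutator theorem \cite{CM}, \cite[\S4.1]{Ta} gives
\begin{equation}\label{CM}
\|[L_1,f]g\|_{L^q}+\|[L_0,f]\p g\|_{L^q}\les\|f\|_{W^{1,\infty}}\|g\|_{L^q},
\end{equation}
with a constant depending on $q$ and on finitely many seminorms of the symbols.

The next lemma freezes a coefficient at a Lipschitz approximation. It is proved in Appendix A.

\begin{lemma}\label{freeze}
If $\|\nabla\tilde f\|_{L^\infty}+\la\|f-\tilde f\|_{L^\infty}\le a$ and $\|\nabla\tilde g\|_{L^\infty}+\la\|g-\tilde g\|_{L^\infty}\le a'$, then
$$\|P_\la(f\p g)-\tilde f\p g_\la\|\les a[g]_\la+a'[f]_\la .$$
\end{lemma}

In the following estimate $\bV$ need not solve any equation.

\begin{proposition}[Energy estimate]\label{energy}
Let $\K$ be a compact convex subset of $\{\rho,\theta>0\}$ containing $V_\infty$. There are $\eta\in(0,1)$ and $C_0$, depending only on $\K$, $s$ and the constitutive functions, with the following property. Suppose that $\bV$ takes values in $\K$ and $1+\|\nabla_{t,x}\bV(t)\|_{L^\infty}\le\ell(t)$. Let $0<\nu\le1$, and let $V$ be an $H^4$ solution with $w\le\eta$. Then, for every weight $m$,
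\begin{equation}\label{en}
\|V(t)\|_{(m)}^2+\nu\int_0^t\|\nabla U\|_{(m)}^2\le C_0\|V(0)\|_{(m)}^2\exp\Big(C_0\int_0^t(\ell^2+b^2)\Big).
\end{equation}
\end{proposition}

\begin{proof}
For small $\eta$ the values of $V$ lie in a fixed compact subset of $\{\rho,\theta>0\}$. Set
$$d_\la=\nu^{\frac12}\min(\la,\nu^{-1}),\qquad \D_\la=\nu\la^2\|U_\la\|^2+d_\la^2\|\rho_\la\|^2 .$$
We shall use $d_\la\le\nu^{1/2}\la$, $d_\la\le\nu^{-1/2}$, and their consequence $d_\la^2\le\la$.

\emph{Step 1. The localized system.}
Let $\tilde v=\bar v$ if $\la\le\nu^{-1}$, and $\tilde v=v$ otherwise. We apply Lemma \ref{freeze} with three kinds of approximation:
\begin{itemize}
\item[(I)] $\Phi(V)$ by $\Phi(\bV)$, with constant $\les\ell+\la w\le\ell+b\nu^{1/2}\la$;
\item[(II)] $v$ by $\tilde v$, with constant $\les\ell+bd_\la$;
\item[(III)] $\nabla U$ or $G^j$ by $0$, with constant $\les b\nu^{-1/2}\la$.
\end{itemize}
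In the continuity equation we use (I) for $\rho$ and (II) for $v$. In the other equations we use (I) and (III). Let $\tilde A^j$ be $A^j(\bV)$ with its $(\rho,\rho)$ entry replaced by $\tilde v^j$. Then $\bar A^0\tilde A^j$ is still symmetric, and
\begin{equation}\label{loc}
\p_tV_\la+\tilde A^j\p_jV_\la=\nu(0,\bar B^{ij}\p_i\p_jU_\la)+(R^\rho_\la,R^U_\la),
\end{equation}
\begin{equation}\label{rem}
\begin{aligned}
\|R^\rho_\la\|&\les(\ell+bd_\la)x_\la+bz_\la,\\
\|R^U_\la\|&\les(\ell+b\nu^{\frac12}\la)x_\la+\nu^{\frac12}(\ell+\la w)z_\la .
\end{aligned}
\end{equation}
Here $x_\la$ is the sum of $[\,\cdot\,]_\la$ over the components of $V$, $A^j(V)$ and $B^{ij}(V)$, and
$$z_\la=\nu^{\frac12}\Big(\la[U]_\la+[\nabla U]_\la+\sum_j[G^j]_\la\Big).$$
With $\D=\sum m_\la^2\D_\la$, the bounds \eqref{tame} give
\begin{equation}\label{xz}
\sum m_\la^2x_\la^2\les\|V\|_{(m)}^2,\qquad \sum m_\la^2z_\la^2\les\D+b^2\|V\|_{(m)}^2 .
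\end{equation}

\emph{Step 2. The dyadic energy.}
To obtain damping of the density we add the cross term of Matsumura--Nishida and Kawashima \cite{MN,Ka}, in the frequency dependent form used by Danchin \cite{D1}:
$$\E_\la=\frac12\int\bar A^0V_\la\cdot V_\la\,dx+\epsilon_0\frac{d_\la^2}{\la^2}\int v_\la\cdot\nabla\rho_\la\,dx .$$
Since $d_\la^2\le\la$, we have $\E_\la\approx\|V_\la\|^2$ for small $\epsilon_0$.

Let $\la\ge2$. The entries of $\p_t\bar A^0$ and $\p_j(\bar A^0\tilde A^j)$ are $O(\ell)$, except that the $(\rho,\rho)$ entry of the latter is $O(\ell+bd_\la)$. In the viscous term we integrate by parts using \eqref{B}, and we recall that $\|\nabla v_\la\|^2=\|\dv v_\la\|^2+\|\curl v_\la\|^2$. Thus, with some $c_0>0$,
\begin{align*}
\frac{d}{dt}\frac12\int\bar A^0V_\la\cdot V_\la+c_0\nu\la^2\|U_\la\|^2
\les{}&\ell\|V_\la\|^2+bd_\la\|\rho_\la\|^2+\nu\la\ell\|U_\la\|^2\\
&+\|R_\la^\rho\|\|\rho_\la\|+\|R_\la^U\|\|U_\la\| .
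\end{align*}
The derivative of $\int v_\la\cdot\nabla\rho_\la$ is $\int(\p_tv_\la\cdot\nabla\rho_\la-\dv v_\la\,\p_t\rho_\la)$. Inserting \eqref{loc} and using $\bar p_\rho>0$, we find
\begin{align*}
\frac{d_\la^2}{\la^2}\frac{d}{dt}\int v_\la\cdot\nabla\rho_\la+c_0d_\la^2\|\rho_\la\|^2
\les{}&d_\la^2(1+\nu\la)\|U_\la\|\|\rho_\la\|+d_\la^2\|U_\la\|^2\\
&+\frac{d_\la^2}{\la}\big(\|R_\la^U\|\|\rho_\la\|+\|R_\la^\rho\|\|U_\la\|\big).
\end{align*}
Now $d_\la(1+\nu\la)\le2\nu^{1/2}\la$. So the first two terms on the right are absorbed by the two damping terms once $\epsilon_0$ is small. Altogether $\|R_\la^\rho\|$ is multiplied by at most $C\|V_\la\|$, and $\|R^U_\la\|$ by at most $C\varphi_\la$, where $\varphi_\la=\|U_\la\|+\la^{-1}d_\la^2\|\rho_\la\|$. Observe that
$$\varphi_\la\les\|V_\la\|\les x_\la,\qquad \nu^{\frac12}\la\varphi_\la+d_\la\|V_\la\|\les\D_\la^{\frac12}.$$
Hence \eqref{rem} yields, with some $c_1>0$,
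\begin{equation}\label{dyad}
\frac{d}{dt}\E_\la+c_1\D_\la\les\ell x_\la^2+(b+\ell)x_\la\big(z_\la+\D_\la^{\frac12}\big)+wz_\la\D_\la^{\frac12}.
\end{equation}
For $\la=1$ the same computation gives \eqref{dyad} without the term $c_1\D_1$. That term can be added because $\D_1\les x_1^2$ and $\ell\ge1$.

\emph{Step 3. Summation.}
Let $\E=\sum m_\la^2\E_\la\approx\|V\|_{(m)}^2$. From \eqref{dyad} and \eqref{xz},
$$\frac{d}{dt}\E+c_1\D\les\ell\E+(b+\ell)\E^{\frac12}(\D+b^2\E)^{\frac12}+w(\D+b^2\E).$$
If $\eta$ is small, this implies $\frac{d}{dt}\E+\frac12c_1\D\les(\ell^2+b^2)\E$. Gronwall's inequality gives \eqref{en}.
\end{proof}

\section{\bf Reduction to the distance estimate}\label{sec3}

From now on $\bV$ is admissible, $\K$ contains its range, $\eta$ is given by Proposition \ref{energy}, and
$$\ell(t)=1+\|\nabla_{t,x}\bV(t)\|_{L^\infty}+\|\nabla\bV(t)\|_{C^\alpha}.$$
By (A1) and the Euler equations, $\ell\in L^2(0,T)$.

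\begin{theorem}[Main estimate]\label{dist}
For each $M$ there are $\nu_1,C>0$ with the following property. Let $\nu\le\nu_1$, and let $V$ be an $H^4$ solution on $[0,T_1]\subset[0,T]$ that satisfies \eqref{BA} and $\|W(0)\|_{H^s}\le\nu$. Then
$$\|W\|_{L^\infty L^2}\le C\nu,\qquad \|W\|_{L^\infty H^{s-1}}\le C\nu^{\frac12},\qquad \|w\|_{L^2}\le C\nu^{\frac12+\delta}.$$
\end{theorem}

Since $s-\frac12>\frac32$, we have
\begin{equation}\label{GN}
\|f\|_{L^q}\les\|f\|_{H^{s-1}}^{\frac12}\|f\|_{H^s}^{\frac12},\qquad 2\le q\le\infty .
\end{equation}
Thus \eqref{BA} implies, with constants depending on $M$ and $T$,
\begin{equation}\label{bsmall}
\|\nabla U\|_{L^2L^q}\les\nu^{-\frac14}\quad(2\le q\le\infty),\qquad \|b\|_{L^2}\les\nu^{\frac\delta2}.
\end{equation}
We also need a stability estimate at fixed viscosity, proved in Appendix B.

\begin{lemma}\label{stab}
Let $\nu>0$, and let $V_1,V_2\in\mathcal X_T^s$ solve \eqref{NSF}. Then $\|V_1-V_2\|_{L^\infty L^2}\le C\|(V_1-V_2)(0)\|$. The constant depends only on $\nu$, $T$, and the norms and lower bounds in the definition of $\mathcal X_T^s$.
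\end{lemma}

\begin{proof}[Proof of Theorem \ref{transfer} assuming Theorem \ref{dist}]
Let $V_0=\bV(0)$. Choose $M$ so large that \eqref{en}, with $m_\la=\la^s$, bounds the second quantity in \eqref{BA} by $M/2$ whenever $\|V(0)-V_0\|_{H^s}\le1$ and $\|b\|_{L^2}\le1$. This is possible because $C_0$ does not depend on $M$.

Fix a small $\nu$. Let $V_{(n)}$ be the maximal $H^4$ solution with data $V_\infty+P_{\le n}(V_0-V_\infty)$, where the dyadic number $n$ is so large that these data are within $\nu$ of $V_0$ in $H^s$. Then \eqref{BA} holds for small $T_1$. On any interval on which it holds, \eqref{bsmall} gives $\|b\|_{L^2}\le1$, so $M$ can be replaced by $M/2$. Theorem \ref{dist} and \eqref{GN} give
$$w\les\nu^{\frac14},\qquad \|w\|_{L^2}\les\nu^{\frac12+\delta}.$$
These improve the other two bounds in \eqref{BA} if $\nu\le\nu_0$, with $\nu_0$ independent of $n$ and $T_1$. By continuity, \eqref{BA} holds for as long as $V_{(n)}$ exists in $[0,T]$. Proposition \ref{energy} with $m_\la=\la^4$ then bounds its $H^4$ norm, so it exists on all of $[0,T]$.

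To pass to the limits we use a slowly growing weight, as in \cite{KT}. Choose $\omega_\la\uparrow\infty$ with $\omega_1=1$ and $\omega_{2\la}\le2\omega_\la$, such that $\|V_0\|_{(m)}<\infty$ for $m_\la=\la^s\omega_\la$. By \eqref{en},
\begin{equation}\label{tail}
\|(1-P_{\le\la})V_{(n)}\|_{L^\infty H^s}\les\omega_\la^{-1}
\end{equation}
uniformly in $n$ and $\nu$. By Lemma \ref{stab}, $V_{(n)}-V_\infty$ converges in $C([0,T];L^2)$ as $n\to\infty$, and by \eqref{tail} it converges in $C([0,T];H^s)$. The limit $V^\nu$ solves \eqref{NSF} and inherits \eqref{unif}, \eqref{rate} and \eqref{tail}. It is unique by Lemma \ref{stab}. Finally, the $L^2$ bound in \eqref{rate}, together with \eqref{tail} and $\bV-V_\infty\in C([0,T];H^s)$, shows that $V^\nu-\bV\to0$ in $C([0,T];H^s)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $T<T_E$, the norms in \eqref{data} are bounded along $\bV$ on $[0,T]$. Finitely many applications of Theorem \ref{AZ} show that $\bV$ is admissible on $[0,T]$, and (ii) follows from Theorem \ref{transfer}. Taking $T=T_0$ gives (i) for $\nu\le\nu_0$, with constants that depend on the data only through $M_0$.

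It remains to treat $\nu_0\le\nu\le1$, where a crude argument suffices. Let $\K$ be a compact convex neighborhood of the set of values allowed by \eqref{data}. Apply Proposition \ref{energy} with $\bV$ replaced by the time independent function $V_\infty+P_{\le\la}(V_0-V_\infty)$. Here $\la$ is chosen, in terms of $M_0$, so that this function takes values in $\K$ and is within $\eta/4$ of $V_0$ in $L^\infty$. Then $\ell$ is a constant. As long as the first two bounds in \eqref{BA} hold, \eqref{sys} gives $\|\p_tV\|\le C_M$. By interpolation and \eqref{GN},
$$\|V(t)-V(0)\|_{L^\infty}\le C_Mt^{\frac14},\qquad \int_0^tb^2\le2\nu_0^{-1}t+C_Mt^{\frac12}.$$
So these two bounds improve themselves up to a time depending only on $M_0$ and $\nu_0$. We conclude by approximating the data as above.
\end{proof}

\section{\bf Control of the acoustic part}\label{sec4}

In this section and the next we work under the hypotheses of Theorem \ref{dist}, with $\nu$ small. Implicit constants may depend on $M$ and on the quantities in Definition \ref{adm}, but not on $\nu$ or $T_1$. Let $\Lambda$ be the dyadic number with $\frac12\nu^{-1}<\Lambda\le\nu^{-1}$. Since $s-\frac32\ge\frac12+\beta$, Bernstein's inequality gives
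\begin{equation}\label{high}
\|(1-P_{\le\Lambda})f\|_{L^q}\les\nu^{\frac12+\beta}\|f\|_{H^s},\qquad 2\le q\le\infty .
\end{equation}
The difference $W$ satisfies
\begin{equation}\label{Weq}
\p_tW+\bar A^j\p_jW=F,\qquad F=-(A^j(V)-A^j(\bV))\p_jV+\nu(0,\N).
\end{equation}
We call a function \emph{negligible} if it is a finite sum of terms $\Phi(\bV)F$ and $\Phi(\bV)(\p_j\bV)W$, where $\Phi$ is smooth and arbitrary components are taken.

\begin{lemma}\label{low}
We have $\|W\|_{L^\infty L^2}\les\nu$ and $\|W\|_{L^\infty H^{s-1}}\les\nu^{1/2}$. For every negligible $f$,
\begin{equation}\label{H1}
\|W\|_{L^\infty H^1}+\|f\|_{L^1H^1}\les\nu^{\frac12+\beta}.
\end{equation}
\end{lemma}

\begin{proof}
In $F$ we split $\p_jV=\p_j\bV+\p_jW$. By \eqref{BA} we have $\|\N\|\les\|V\|_{H^2}+\|\nabla V\|_{L^4}^2\les1$ and $\|\nabla W\|\les\|W\|^{1/2}$. So $F$, and any negligible $f$, satisfy
$$\|f\|\les\ell\|W\|+w\|W\|^{\frac12}+\nu\les(\ell+b^2)\|W\|+\nu .$$
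The energy inequality for \eqref{Weq} with symmetrizer $\bar A^0$, together with \eqref{bsmall}, gives
\begin{equation}\label{L2}
\|W\|_{L^\infty L^2}+\|f\|_{L^1L^2}\les\nu .
\end{equation}

Next, $A^j(V)-A^j(\bV)$ is the product of $W$ with a smooth function of $(V,\bV)$. By \eqref{prod} its $H^r$ norm is $\les\|W\|_{H^r}$ for $0\le r\le s$. We estimate its product with $\p\bV$ by \eqref{tame} and its product with $\p W$ by the second bound in \eqref{prod}. The first bound in \eqref{prod} gives $\|\N\|_{H^{s-1}}\les\|\nabla U\|_{H^s}$. Therefore
$$\|f\|_{H^{s-1}}\les\ell\|W\|_{H^{s-1}}+w+\nu\|\nabla U\|_{H^s}.$$
Apply $P_\la$ to \eqref{Weq}. By Lemma \ref{freeze}, with $\bar A^j$ approximated by itself and $W$ by $0$,
$$\|P_\la(\bar A^j\p_jW)-\bar A^j\p_jW_\la\|\les\ell[W]_\la+\la w\sum_j[\bar A^j]_\la .$$
Multiplied by $\la^{s-1}$ and summed in $\ell^2$, the right side is $\les\ell\|W\|_{H^{s-1}}+w$. By \eqref{BA}, the integral in time of $w+\nu\|\nabla U\|_{H^s}$ is $O(\nu^{1/2})$. The energy inequality thus gives
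\begin{equation}\label{Hs1}
\|W\|_{L^\infty H^{s-1}}+\|f\|_{L^1H^{s-1}}\les\nu^{\frac12}.
\end{equation}
Interpolation between \eqref{L2} and \eqref{Hs1} gives \eqref{H1}, because $1-\frac1{2(s-1)}=\frac12+\beta$.
\end{proof}

This proves the first two assertions of Theorem \ref{dist}, and by \eqref{GN} also $w\les\nu^{1/4}$. We now put (A2) in first order form.

\begin{lemma}\label{pair}
Let $a_1,a_2$ be smooth functions of $\bV$ with $a_1a_2=\bar c^2$. Suppose that $(\phi,X)\in C([0,T_1];H^s)$ solves
$$\bD\phi+a_1\dv X=f,\qquad \bD X+a_2\nabla\phi=f'.$$
Then $\|\jap^{-\delta}\phi\|_{L^2L^\infty}\les\|(\phi,X)\|_{L^\infty H^1}+\|(f,f')\|_{L^1H^1}$.
\end{lemma}

\begin{proof}
Let $\psi=-a_1\dv X$. Then
$$\bD\phi=\psi+f,\qquad \bD\psi=\bar c^2\Delta\phi+f_1,\qquad \|f_1\|\les\ell\|(\phi,X)\|_{H^1}+\|f'\|_{H^1}.$$
This is the wave equation in (A2), written as a system, with source $(f,f_1)\in L^1(H^1\times L^2)$. Apply Duhamel's formula, Minkowski's inequality and (A2).
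\end{proof}

Let $\PP$ be the Leray projection and $\QQ=1-\PP$. Write $W=(W^\rho,u,W^\theta)$, and let $\pi=\bar p_\rho W^\rho+\bar p_\theta W^\theta$ be the linearized pressure difference.

\begin{proposition}\label{acoustic}
For $2\le q<\infty$ we have $\|(\pi,\QQ u)\|_{L^2L^q}\les\nu^{\frac12+3\delta}$.
\end{proposition}

\begin{proof}
From \eqref{Weq} and \eqref{prim},
\begin{equation}\label{piu}
\bD\pi+\bar\rho\bar c^2\dv u=f,\qquad \bD u+\bar\rho^{-1}\nabla\pi=f',
\end{equation}
with $f,f'$ negligible. Now let $L_j=\jap^{-1}\p_j$, $\phi=L_ju^j$ and $X^j=L_j\pi$. Applying $L_j$ to \eqref{piu}, we obtain the system of Lemma \ref{pair} for $(\phi,X)$ with $a_1=\bar\rho^{-1}$ and $a_2=\bar\rho\bar c^2$. Its sources consist of $L_j(f,f')$ and of commutators $[a,L_j]\p g$, where $a$ is a smooth function of $\bV$ and $g$ is $\pi$ or $u$. Since
$$\p\big([a,L_j]\p g\big)=[\p a,L_j]\p g+[a,L_j]\p(\p g),$$
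\eqref{CM} bounds each commutator in $H^1$ by $C\ell\|W\|_{H^1}$. Lemma \ref{pair}, applied to both $(\pi,u)$ and $(\phi,X)$, and \eqref{H1} give
$$\|\jap^{-\delta}(\pi,\phi)\|_{L^2L^\infty}\les\nu^{\frac12+\beta}.$$
As $\QQ u=\nabla\Delta^{-1}\jap\phi$, it follows that $\|P_\la(\pi,\QQ u)\|_{L^2L^\infty}\les\la^\delta\nu^{1/2+\beta}$ for $\la\ge2$. For $\la=1$ this is a consequence of \eqref{L2} and Bernstein's inequality. By \eqref{L2} the same bound holds in $L^2L^2$, and hence in $L^2L^q$. We sum over $\la\le\Lambda$ and use \eqref{high} for the remaining frequencies. The result is $O(\nu^{1/2+\beta-\delta})$, and $\beta\ge4\delta$.
\end{proof}

\section{\bf Control of the entropy and the solenoidal velocity}\label{sec5}

Fix an even integer $q\ge3/\delta$ and set
$$\Theta(t)=\|W(t)\|_{L^q}+\nu\|\nabla U(t)\|_{L^q}.$$
Our goal is the bound $\|\Theta\|_{L^2}\les\nu^{1/2+2\delta}$.

\subsection{The normalized difference}
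Write \eqref{NSF} in conservation form,
$$\p_t\mathcal C(V)+\p_j\mathcal F^j(V)=\nu\p_i\big(\mathcal B^{ij}(V)\p_jU\big),\qquad \mathcal C(V)=(\rho,\rho v,\rho E).$$
Comparison with \eqref{sys} shows that $A^j=(\mathcal C')^{-1}(\mathcal F^j)'$ and $(\mathcal C')^{-1}\mathcal B^{ij}\p_i\p_jU=(0,B^{ij}\p_i\p_jU)$. Define
\begin{equation}\label{Z}
Z=(Z^\rho,Z^v,Z^\theta)=\mathcal C'(\bV)^{-1}\big(\mathcal C(V)-\mathcal C(\bV)\big)=W+O(|W|^2),
\end{equation}
and let $\sigma=\bar S_\rho Z^\rho+\bar S_\theta Z^\theta$ be the linearized entropy difference. Both $Z$ and $\sigma$ are bounded in $H^s$. We denote by $\mathrm{Err}$ any expression $H_0+\dv H_1$ with
$$|H_0|\les\ell\,(|W|+\nu|\nabla U|),\qquad |H_1|\les w\,(|W|+\nu|\nabla U|).$$
This class is preserved under multiplication by smooth functions of $\bV$.

\begin{lemma}\label{norm}
For some scalar function $\Psi$,
\begin{equation}\label{conv}
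\bD\sigma=\nu\frac{\bar\kappa}{\bar\rho\bar\theta}\Delta\theta+\mathrm{Err},\qquad
\bD Z^v=\nabla\Psi+\nu\frac{\bar\mu}{\bar\rho}\Delta\PP v+\mathrm{Err}.
\end{equation}
Moreover there are smooth functions $k_1>0$ and $k_2$ of $\bV$ such that
\begin{equation}\label{theta}
\theta=\bar\theta+k_1\sigma+k_2\pi+O(|W|^2),\qquad \PP v=\PP\bar v+\PP Z^v+\PP\,O(|W|^2).
\end{equation}
\end{lemma}

\begin{proof}
By Taylor's formula, $\mathcal F^j(V)-\mathcal F^j(\bV)=(\mathcal F^j)'(\bV)Z+O(|W|^2)$ and $\mathcal B^{ij}(V)=\mathcal B^{ij}(\bV)+O(|W|)$. Subtract the Euler equations for $\bV$ from the conservation form and multiply by $\mathcal C'(\bV)^{-1}$. This gives
$$\p_tZ+\bar A^j\p_jZ=\nu(0,\bar B^{ij}\p_i\p_jU)+\mathrm{Err}.$$
By \eqref{thermo}, $S_\theta=e_\theta/\theta$ and $S_\rho=-p_\theta/\rho^2$. So the terms containing $\dv Z^v$ cancel in $\bD\sigma$, and \eqref{B} yields the first equation in \eqref{conv}. In the velocity component, the terms
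$$\bar\rho^{-1}(\bar p_\rho\nabla Z^\rho+\bar p_\theta\nabla Z^\theta)\quad\text{and}\quad\nu\bar\rho^{-1}(2\bar\mu+\bar\mu')\nabla\dv v$$
are gradients up to terms of type $H_0$, and $-\curl\curl v=\Delta\PP v$. This gives the second equation.

Finally let $J=p_\rho S_\theta-p_\theta S_\rho=p_\rho e_\theta/\theta+p_\theta^2/\rho^2$, which is positive. Then $\bar JW^\theta=\bar p_\rho\sigma-\bar S_\rho\pi+O(|W|^2)$. Together with \eqref{Z} this proves \eqref{theta}, with $k_1=\bar p_\rho/\bar J$.
\end{proof}

\subsection{Dyadic estimates}
Let $N$ be the dyadic number with $\nu^{-1/2}\le N<2\nu^{-1/2}$. The frequencies below $N$ feel no effective diffusion, and we treat them as a single block. Define
$$\Pi_N=P_{\le N}-P_1,\qquad \Pi_\la=P_\la\quad(N<\la\le\Lambda).$$
Uniformly in $\la$ and $\nu$, the symbols of $\Pi_\la$ and $\Pi_\la\PP$ lie in $S^0_{1,0}$, and those of $\la^{-1}\Delta\Pi_\la$ lie in $S^1_{1,0}$. Note that $\nu\la\le1$ throughout this range.

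\begin{lemma}\label{dy}
Let $N\le\la\le\Lambda$, and let $y$ be $\Pi_\la\sigma$ or a component of $\Pi_\la\PP Z^v$. Then, for $t\le T_1$,
$$\|y\|_{L^2([0,t];L^q)}\les(\nu\la^2)^{-\frac12}\Big(\nu+\int_0^t\ell\Theta\Big)+\nu^{\frac\delta2}\|\Theta\|_{L^2(0,t)}+\nu^{\frac12+3\delta}+\la^{-1-\alpha}.$$
\end{lemma}

\begin{proof}
We first claim that, for a smooth positive function $k$ of $\bV$,
\begin{equation}\label{td}
\bD y-\nu k\Delta y=H,\qquad \|H\|_{L^q}\les(\ell+\la w)\Theta+\nu\la^2\big(\|\pi\|_{L^q}+\la^{-1-\alpha}\ell\big).
\end{equation}
Apply $\Pi_\la$ to the first equation in \eqref{conv}, and $\Pi_\la\PP$ to the second; the latter removes $\nabla\Psi$. The terms $\mathrm{Err}$ contribute $O((\ell+\la w)\Theta)$ in $L^q$. By \eqref{CM}, the commutator with $\bar v\cdot\nabla$ contributes $O(\ell\|W\|_{L^q})$, and the commutator with the coefficient of the viscous term contributes $O(\nu\ell\|\nabla U\|_{L^q})$.

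It remains to consider $\nu\Delta\Pi_\la\theta$ and $\nu\Delta\Pi_\la\PP v$, into which we insert \eqref{theta}. The quadratic terms give $O(\nu\la^2w\|W\|_{L^q})=O(\la w\Theta)$, and $k_2\pi$ gives $O(\nu\la^2\|\pi\|_{L^q})$. By \eqref{CM},
$$\|\nu\Delta\Pi_\la(k_1\sigma)-\nu k_1\Delta\Pi_\la\sigma\|_{L^q}\les\nu\la\ell\|\sigma\|_{L^q}\les\ell\Theta .$$
Lastly, $\|P_{\la'}\nabla\bV\|_{L^q}\les(\la')^{-\alpha}\ell$, by interpolation between $L^2$ and $L^\infty$. Since $\alpha<1$, the terms $\bar\theta$ and $\PP\bar v$ give $O(\nu\la^{1-\alpha}\ell)$. This proves \eqref{td}.

Multiply \eqref{td} by $y^{q-1}$ and integrate. Using $\|\nabla y\|_{L^q}\les\la\|y\|_{L^q}$ and $\nu\la\le1$, we get
$$\frac1q\frac{d}{dt}\|y\|_{L^q}^q+(q-1)\nu\int k\,y^{q-2}|\nabla y|^2\les\ell\|y\|_{L^q}^q+\|H\|_{L^q}\|y\|_{L^q}^{q-1}.$$
If $\la>N$, the function $y$ has spectrum in an annulus of radius $\la$, and
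$$\|y\|_{L^q}^q=-(q-1)\int y^{q-2}\nabla y\cdot\nabla\Delta^{-1}y\les\la^{-1}\Big(\int y^{q-2}|\nabla y|^2\Big)^{\frac12}\|y\|_{L^q}^{\frac q2}.$$
This inequality is due to Danchin \cite{D2}. It bounds the diffusion term from below by $c_0\nu\la^2\|y\|_{L^q}^q$. If $\la=N$, then $\nu\la^2\le4$, and such a term may simply be added to both sides. Since $\|y\|_{L^q}\les\Theta$, in both cases
$$\frac{d}{dt}\|y\|_{L^q}+c_0\nu\la^2\|y\|_{L^q}\les(\ell+\la w)\Theta+\nu\la^2\big(\|\pi\|_{L^q}+\la^{-1-\alpha}\ell\big).$$
Convolution with $e^{-c_0\nu\la^2t}\mathbf 1_{t>0}$ maps $L^1$ to $L^2$ with norm $O((\nu\la^2)^{-1/2})$, and $L^2$ to $L^2$ with norm $O((\nu\la^2)^{-1})$. We have $\|y(0)\|_{L^q}\les\nu$, and by \eqref{BA}
$$(\nu\la^2)^{-\frac12}\la\int_0^tw\Theta\le\nu^{-\frac12}\|w\|_{L^2}\|\Theta\|_{L^2(0,t)}\le\nu^{\frac\delta2}\|\Theta\|_{L^2(0,t)}.$$
Proposition \ref{acoustic} bounds the contribution of $\pi$, and the lemma follows.
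\end{proof}

\subsection{Proof of Theorem \ref{dist}}
Sum Lemma \ref{dy} over the $O(|\log\nu|)$ dyadic values $N\le\la\le\Lambda$. We have $\sum(\nu\la^2)^{-1/2}\les1$ and $\sum\la^{-1-\alpha}\les\nu^{1/2+2\delta}$. The block $P_1$ is $O(\nu)$ by \eqref{L2}, and the frequencies above $\Lambda$ are covered by \eqref{high}. Hence
\begin{equation}\label{sum}
\|(\sigma,\PP Z^v)\|_{L^2([0,t];L^q)}\les\int_0^t\ell\Theta+\nu^{\frac\delta2}|\log\nu|\,\|\Theta\|_{L^2(0,t)}+\nu^{\frac12+2\delta}.
\end{equation}
Since $J>0$, the pair $(\pi,\sigma)$ determines $(W^\rho,W^\theta)$ up to $O(|W|^2)$. Also $u=\QQ u+\PP Z^v+\PP\,O(|W|^2)$. Therefore
$$\|W\|_{L^q}\les\|(\pi,\QQ u,\sigma,\PP Z^v)\|_{L^q}+w\|W\|_{L^q},$$
and the last term is absorbed because $w\les\nu^{1/4}$. By \eqref{bsmall}, $\nu\|\nabla U\|_{L^2L^q}\les\nu^{3/4}\le\nu^{1/2+2\delta}$. Combining these facts with \eqref{sum} and Proposition \ref{acoustic}, we obtain for small $\nu$
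\begin{equation}\label{volt}
\|\Theta\|_{L^2(0,t)}\le C_1\nu^{\frac12+2\delta}+C_1\int_0^t\ell\Theta,\qquad 0\le t\le T_1 .
\end{equation}
Split $[0,T_1]$ into intervals $[t_j,t_{j+1}]$ on which $C_1\|\ell\|_{L^2(t_j,t_{j+1})}\le\frac12$. Their number is bounded in terms of $C_1\|\ell\|_{L^2(0,T)}$. By \eqref{volt},
$$\|\Theta\|_{L^2(0,t_{j+1})}\le2C_1\nu^{\frac12+2\delta}+2C_1\|\ell\|_{L^2(0,T)}\|\Theta\|_{L^2(0,t_j)} .$$
Induction gives $\|\Theta\|_{L^2(0,T_1)}\les\nu^{1/2+2\delta}$. Finally, Bernstein's inequality and \eqref{high} give
$$w\les\Lambda^{\frac3q}\|W\|_{L^q}+\nu^{\frac12+\beta}\les\nu^{-\delta}\Theta+\nu^{\frac12+\beta}.$$
Thus $\|w\|_{L^2}\les\nu^{1/2+\delta}$. Together with Lemma \ref{low}, this proves Theorem \ref{dist}, and with it Theorems \ref{transfer} and \ref{main}. \qed

\begin{remark}
If the temperature and the function $\sigma$ are deleted throughout, the same argument proves Theorem \ref{transfer} for the barotropic Navier--Stokes equations with $p'(\rho)>0$. Theorem \ref{AZ} with $h\equiv0$ then gives Theorem \ref{main} for the pressure law $p=\rho^\gamma$.
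\end{remark}

\section*{\bf Appendix A: Proof of Lemma \ref{freeze}}

Let $g'=P_{\le\la/8}g$, with $g'=0$ if $\la<8$, and let $g''=g-g'$. Then $P_\la g'=0$. Writing $g=\tilde g+(g-\tilde g)$, we see that $\|\nabla g'\|_{L^\infty}\les a'$. Also $\|\nabla g''\|\les\la[g]_\la$. We decompose
$$P_\la(f\p g)-\tilde f\p g_\la=P_\la(f\p g')+P_\la\big((f-\tilde f)\p g''\big)+[P_\la,\tilde f]\p g''.$$
Only the pieces $f_{\la'}$ with $\la'\ge\la/4$ contribute to the first term, so its norm is $\les a'[f]_\la$. The second term has norm $\les\la^{-1}a\|\nabla g''\|$. So does the third, because the first moment of the kernel of $P_\la$ is $O(\la^{-1})$. \qed

\section*{\bf Appendix B: Proof of Lemma \ref{stab}}

Constants here may depend on $\nu$. Let $X=V_1-V_2=(X^\rho,X^U)$, and let $n(t)=1+\|\nabla U_1\|_{H^s}+\|\nabla U_2\|_{H^s}$, so that $n\in L^2(0,T)$. The gradients of $V_1,V_2$ are bounded in $L^3\cap L^6$. For both solutions,
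$$\|(\nabla U,G^j)\|_{L^\infty}+\|\nabla(\nabla U,G^j)\|_{L^3}\les n .$$
Subtract the two systems \eqref{sys} and test with $X$. The continuity equation gives
$$\frac{d}{dt}\|X^\rho\|^2\les n\|X^\rho\|^2+\|X^\rho\|\,\|X^U\|_{H^1}.$$
By \eqref{B}, the term $\nu B^{ij}(V_1)\p_i\p_jX^U$ contributes at most
$$-c_0\|\nabla X^U\|^2+C\int|\nabla V_1||\nabla X^U||X^U| .$$
This integral, and the similar one that comes from the difference of the $G^j$, are
$$\les\|\nabla X^U\|\,\|X^U\|_{L^3}\les\|X\|^{\frac12}\|X^U\|_{H^1}^{\frac32}.$$
In the remaining terms that contain $\p X$, namely those with coefficients $A^j(V_1)$ and $G^j_1$, we integrate by parts. All other terms are bounded pointwise by
$$|X|\,\big(|\nabla V_2|+|\nabla^2U_2|+|\nabla U_2||\nabla V_2|\big)\,|X^U| .$$
By H\"older's inequality and $H^1\subset L^6$, both groups are $\les n\|X\|\,\|X^U\|_{H^1}$. Young's inequality now gives $\frac{d}{dt}\|X\|^2\les n^2\|X\|^2$, and Gronwall's inequality finishes the proof. \qed

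\end{document}
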